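\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\def\ve{\varepsilon}
\def\R{\mathcal R}
\def\E{\mathbb E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{The limit spectrum of singularly perturbed\\ Neumann problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit of the whole Neumann spectrum of a convection-diffusion operator with small
diffusion. The limit dynamics is the reflected flow, whose orbits may reach the boundary, slide
along it and return to the domain. This flow is neither smooth nor invertible. Assuming that its
chain recurrent set is hyperbolic and has no grazing orbits, we prove that a determinant built from
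its closed orbits is an entire function. The eigenvalues converge, with multiplicities, to the zeros
of this function and to explicit lattices attached to the fixed points. Chaotic recurrent sets are
allowed, and in the plane the assumptions hold for a generic drift. We also identify the limit of
the principal eigenvalue and the logarithmic asymptotics of the principal eigenfunction.
\end{abstract}

\section{Introduction}

We study the behaviour, as $\ve\to0$, of all eigenvalues of the problem
\begin{equation}\label{Pr}
L_\ve u:=\ve a_{ij}(x)\frac{\partial^2u}{\partial x_i\partial x_j}
+b_i(x)\frac{\partial u}{\partial x_i}+c(x)u=\lambda u\quad\text{in }\Omega,
\qquad \frac{\partial u}{\partial\nu}=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\mathbb R^N$ is a bounded domain with outward normal $\nu$. The principal
eigenvalue $\lambda_\ve$ is the growth rate of a convection-diffusion process with a reflecting wall.
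The other eigenvalues give its relaxation rates and oscillation frequencies. The operator is not
self-adjoint, and these eigenvalues cannot be reached by comparison or variational arguments.

The limit of the principal eigenvalue was found by Kifer for drifts with finitely many hyperbolic
points and cycles \cite{K80}. For general hyperbolic sets, on a closed manifold or with the Dirichlet
condition, he identified it with a topological pressure \cite{K90}. For the Neumann problem,
Piatnitski, Rybalko and Rybalko \cite{PRR} determined the limit of $\lambda_\ve$ and the logarithmic
asymptotics of the eigenfunction. They assume that the Aubry set consists of finitely many hyperbolic
points and cycles, each contained in $\Omega$ or in $\partial\Omega$. Planar Neumann problems with a
large inward pointing drift are treated in \cite{LLZ}.

The rest of the spectrum has been studied on closed manifolds. Dyatlov and Zworski \cite{DZ} proved
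that for an Anosov drift the eigenvalues converge to the Pollicott--Ruelle resonances. See \cite{BKL}
for Anosov maps and \cite{DR} for gradient Morse--Smale flows. Resonances and determinants of
hyperbolic sets of smooth flows were constructed in \cite{DG}. These works concern smooth invertible
dynamics.

A reflecting wall destroys both smoothness and invertibility. An orbit that reaches the wall slides
along it, merges with other orbits, and leaves where $b$ becomes tangent to $\partial\Omega$.
Recurrent orbits of this kind persist under perturbations of $b$, and they are not covered by
\cite{PRR}. In the present work we allow arbitrary hyperbolic sets made of such orbits and describe
the limit of the entire spectrum. It does not depend on $(a_{ij})$. For smooth data the main theorem
of \cite{PRR} follows as a special case.

The main new tool is a representation of the reflected diffusion by random maps that are smooth
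across the flow. After a rescaling and a change of measure, the distance to the wall becomes one and
the same process for a whole family of orbits, even where they leave the wall. We combine this with
an idea of Baladi and Tsujii \cite{BT}: in a dyadic frequency decomposition a hyperbolic transfer
operator splits into a triangular part and a nuclear part. Our weights are a discrete form of the
escape functions of \cite{FRS}, built from quadratic forms as in \cite{Le}.

\section{Problem setup and results}

We assume that
\begin{itemize}
\item[({\bf a1})] $\Omega$ is bounded, $\partial\Omega$ is $C^\infty$, and the coefficients are real
and belong to $C^\infty(\overline\Omega)$;
\item[({\bf a2})] the matrix $a=(a_{ij})$ is symmetric and positive definite in $\overline\Omega$.
\end{itemize}
On $\partial\Omega$ write $b=b_\tau+b_\nu\nu$ with $b_\tau$ tangential. Put
$\Gamma=\{x\in\partial\Omega:b_\nu(x)>0\}$ and $\Omega'=\Omega\cup\Gamma$. The \emph{reflected flow}
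$\varphi^t$ is the Lipschitz semiflow on $\overline\Omega$ defined by the Skorokhod problem \cite{LS}
$$
\dot x=b(x)-\alpha(t)\nu(x),\qquad \alpha\ge0,\qquad \alpha(t)=0\ \text{ if }x(t)\in\Omega .
$$
Thus $\dot x=b$ in $\Omega$ and $\dot x=b_\tau$ on $\Gamma$. Let $\R$ be its chain recurrent set. A
point $x$ belongs to $\R$ if for every $\delta>0$ there are $x_0=x,x_1,\dots,x_n=x$ and $t_i\ge1$ with
$|\varphi^{t_i}x_i-x_{i+1}|<\delta$. The set $\R$ is compact and invariant, and it contains all limit
sets. We exclude grazing on $\R$:
\begin{itemize}
\item[({\bf b1})] if $x\in\R\cap\partial\Omega$ and $b_\nu(x)=0$, then $b\cdot\nabla b_\nu(x)<0$ and no
orbit in $\R$ arrives at $x$ from $\Omega$.
\end{itemize}
We call such $x$ \emph{exit points}. An orbit in $\R$ then consists of interior arcs, which land
transversally on $\Gamma$, and sliding arcs, which end at exit points. Either kind of arc may also
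last forever. The Poincar\'e maps along such an orbit are smooth.

Let $N_x=\{b(x)\}^\perp$ for $x\in\Omega$ and $N_x=\{b(x),\nu(x)\}^\perp$ for $x\in\Gamma$. If $x$ and
$\varphi^tx$ lie in $\R\cap\Omega'$, let $P_x^t:N_x\to N_{\varphi^tx}$ be the derivative of the
Poincar\'e map, the sections at points of $\Gamma$ being taken inside $\partial\Omega$. At a fixed
point put $P^t_x=e^{tB_x}$, where $B_x$ is the linearization of $b$ (in $\Omega$) or of $b_\tau$ (on
$\Gamma$). The hyperbolicity assumption is
\begin{itemize}
\item[({\bf b2})] the fixed points are isolated in $\R$, and there are subspaces $E_x\subset N_x$,
$x\in\R\cap\Omega'$, such that in the splittings $N_x=E_x\oplus E_x^\perp$
$$
P^t_x=\begin{pmatrix}S&S'\\0&U\end{pmatrix},\qquad U\text{ is invertible},\qquad
\|S\|+\|U^{-1}\|\le Ce^{-t/C}.
$$
\end{itemize}
Nothing is assumed about orbits outside $\R$.

To a fixed point $x$ for which $B_x$ has eigenvalues $\beta_j$ we attach the numbers
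\begin{equation}\label{lattice}
c(x)-\sum_{\re\beta_j>0}(n_j+1)\beta_j+\sum_{\re\beta_j<0}n_j\beta_j,\qquad n_j=0,1,2,\dots
\end{equation}
For a closed orbit $\gamma$ of $\varphi^t$ let $t_\gamma$ be its minimal period, $P_\gamma$ its
linearized return map, and $c_\gamma=\int_\gamma c\,{\rm d}t$. By ({\bf b2}) there are finitely many
closed orbits of bounded period. Define
\begin{equation}\label{D}
D(\lambda)=\exp\Bigl(-\sum_\gamma\sum_{k\ge1}
\frac{e^{k(c_\gamma-\lambda t_\gamma)}}{k\,|\det(1-P_\gamma^k)|}\Bigr).
\end{equation}
Sets with multiplicities $\Sigma_\ve\subset\mathbb C$ are said to \emph{converge} to a discrete set
with multiplicities $\Sigma$ if every bounded open set whose boundary avoids $\Sigma$ contains, for
small $\ve$, as many points of $\Sigma_\ve$ as of $\Sigma$. Our main result is

\begin{thm}\label{main}
Assume {\rm({\bf a1}), ({\bf a2}), ({\bf b1}), ({\bf b2})}. Then the series in \eqref{D} converges for
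large $\re\lambda$, and $D$ extends to an entire function. As $\ve\to0$, the eigenvalues of
\eqref{Pr}, counted with algebraic multiplicity, converge to the collection formed by the zeros of $D$
and the numbers \eqref{lattice} of all fixed points.
\end{thm}

Some dynamical assumption is necessary: for $b=0$ and $c=0$ the eigenvalues fill a half-line in the
limit. If there are finitely many closed orbits, then expanding the determinants in \eqref{D} makes
the zeros of $D$ explicit. An orbit for which $P_\gamma$ has eigenvalues $\Theta_j$ contributes the
solutions of
$$
e^{\lambda t_\gamma}=e^{c_\gamma}\prod_{|\Theta_j|>1}|\Theta_j|^{-1}\Theta_j^{-n_j}
\prod_{0<|\Theta_j|<1}\Theta_j^{n_j},\qquad n_j=0,1,2,\dots
$$

We turn to the principal eigenpair. For a fixed point $x$ let $\sigma(\{x\})$ be the number
\eqref{lattice} with all $n_j=0$. For a compact invariant set $\mathcal A\subset\R$ without fixed
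points let $\sigma(\mathcal A)$ be the abscissa of convergence of the series in \eqref{D} restricted
to $\gamma\subset\mathcal A$. This is the periodic orbit form of the pressure used in \cite{K90}. As in
\cite{PRR}, let $d_H(x,x')$ be the infimum of the action
$\frac14\int a^{-1}(v-b)\cdot(v-b)\,{\rm d}t$ over reflected paths $\dot x=v-\alpha\nu$ from $x$ to $x'$.

\begin{thm}\label{select}
Under the assumptions of Theorem \ref{main}, $\lambda_\ve$ converges to the maximum of the abscissa of
convergence in \eqref{D} and of the numbers $\sigma(\{x\})$. Suppose moreover that $\R$ is a finite
disjoint union of $\omega$-limit sets $\mathcal A_k$, and that $\max_k\sigma(\mathcal A_k)$ is attained
only at $\mathcal A_k=\mathcal M$. Then the principal eigenfunction, normalized by $\max u_\ve=1$,
satisfies $-\ve\log u_\ve\to d_H(\cdot,\mathcal M)$ uniformly in $\overline\Omega$.
\end{thm}

In the setting of \cite{PRR} the components of the Aubry set contain all limit sets. They form no
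cycle, since a cycle would itself belong to the Aubry set. Hence their union is $\R$, and the dynamical
assumptions above are satisfied. In the plane these assumptions are generic.

\begin{prop}\label{plane}
Let $N=2$. For a residual set of $b\in C^\infty(\overline\Omega;\mathbb R^2)$, conditions
{\rm({\bf b1}), ({\bf b2})} hold and $\R$ consists of finitely many fixed points and closed orbits.
\end{prop}

For example, let $\Omega$ be the unit disc in $\mathbb C$ and $b(x)=\beta(x-x_*)$, where
$0<|x_*|<1$, $\beta=\alpha+i$, and $\alpha>0$ is small. Every orbit other than $x_*$ spirals out and
passes through the only exit point. So $\R=\{x_*\}\cup\gamma$, where $\gamma$ has one interior arc and
one sliding arc. The limit spectrum consists of the numbers $c(x_*)-n_1\beta-n_2\bar\beta$ with
$n_1,n_2\ge1$, and $(c_\gamma+2\pi in)/t_\gamma$ with $n\in\mathbb Z$.

\section{Reduction to an averaged transfer operator}\label{S3}

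Throughout, $h=\sqrt\ve$, and the norm of a function is its supremum norm. A quantity is
\emph{negligible}, or $O(\ve^\infty)$, if it is $O(\ve^q)$ for every $q$. It is \emph{polynomially
bounded} if it is $O(\ve^{-q})$ for some $q$.

We first introduce coordinates $(v,z)$, called \emph{charts}, around the points of $\Omega'$. At an
interior point with $b\neq0$ take $(s,z)$ with $b=\partial_s$, and put $v=s$. At an interior fixed
point take $z=x$, with no variable $v$. Near a point of $\Gamma$ the problem
\begin{equation}\label{eik}
a\nabla y\cdot\nabla y+b\cdot\nabla y=0,\qquad
y=0\ \text{ and }\ \nabla y=-\frac{b_\nu}{a\nu\cdot\nu}\,\nu\ \text{ on }\partial\Omega,
\end{equation}
is noncharacteristic and has a smooth solution $y\ge0$. Put $\rho_0=a\nabla y\cdot\nabla y$. Complete
$y$ by coordinates that are constant along $b$, so that $b=-\rho_0\partial_y$. At a fixed point call
them $z$ and put $v=y$. Otherwise choose them as $(s,z)$ with $b_\tau=\rho_0\partial_s$ on
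$\partial\Omega$, and put $v=(y,s)$. Except in the charts of fixed points, $z$ is a local first
integral of the reflected flow.

There are no such coordinates at exit points. We therefore use a clock that does not run there. By
({\bf b1}) and compactness there is a smooth $\rho\ge0$, with compact support in $\Omega'$, such that
every forward orbit in $\R$ meets $\{\rho>0\}$. We take $\rho=1$ near interior fixed points and
$\rho=\rho_0$ near boundary fixed points. Every orbit accumulates on $\R$, so by compactness
\begin{equation}\label{clock}
\int_0^t\rho(\varphi^{t'}x)\,{\rm d}t'\ge t/C-C\qquad(x\in\overline\Omega,\ t\ge0).
\end{equation}
Let $\rho_\ve=\rho+e^{-1/\ve}\rho_1$, where $\rho_1\ge0$ is smooth, vanishes near the fixed points, and
is positive on $\{\rho=0\}$. With the Neumann condition, the operator
$$
G_\ve(\lambda)=\rho_\ve^{-1}(L_\ve-\lambda)
$$
generates a compact analytic semigroup in $C(\overline\Omega)$. Let $X_t$ be the reflected diffusion
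generated by $L_\ve-c$, and let $A_t=\int_0^t\rho_\ve(X)$ be its \emph{clock}. For a smooth, compactly
supported, complex function $\chi$ put
\begin{equation}\label{K}
K_\ve u(x)=\int_0^\infty\chi(\theta)\,e^{\theta G_\ve(\lambda)}u(x)\,{\rm d}\theta
=\E_x\int_0^\infty\chi(A_t)\,e^{\int_0^t(c(X)-\lambda)}(\rho_\ve u)(X_t)\,{\rm d}t .
\end{equation}
The last expression, with $X_t=\varphi^tx$ and $\rho$ in place of $\rho_\ve$, defines $K_0$.

On bounded time intervals $\E\sup|X_t-\varphi^tx|^q\le C_qh^q$ for all $q$. This follows, as in
\cite{LS}, from It\^o's formula for $e^{-C(d(X_t)+d(\varphi^tx))}|X_t-\varphi^tx|^2$, where $d$ is
smooth and equals the distance to $\partial\Omega$ near $\partial\Omega$. By \eqref{clock} and the
Markov property, the clock gains one unit in each time interval of a suitable fixed length, except with
negligible conditional probability. So the times $t\ge C$ contribute negligibly to \eqref{K}. For small
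$\ve$, and uniformly for bounded $\lambda$, we obtain
\begin{equation}\label{basic}
\|K_\ve u\|\le C\|\chi\|\,\|u\|,\qquad \|K_\ve u-K_0u\|\le Ch\|\chi\|_{C^1}\|u\|_{C^1}.
\end{equation}
We also obtain a \emph{localization property}: $K_\ve u(x)=O(\ve^\infty)\|u\|$ if the deterministic
curve $(\varphi^tx,A_t)$ keeps a fixed distance from $\supp(\rho u)\times\supp\chi$.

Put $\theta_\gamma=\int_\gamma\rho\,{\rm d}t$, and define a measure $\mathfrak m_\lambda$ on
$(0,\infty)$ by
\begin{equation}\label{m}
\langle\mathfrak m_\lambda,\chi\rangle=
\sum_{\gamma,k}\frac{\theta_\gamma\chi(k\theta_\gamma)e^{k(c_\gamma-\lambda t_\gamma)}}
{|\det(1-P_\gamma^k)|}
+\sum_{x\text{ fixed}}\int_0^\infty\frac{\rho(x)\chi(\rho(x)t)\,e^{t(c(x)-\lambda)}}
{|\det(1-e^{tB_x})|}\,{\rm d}t .
\end{equation}
It is the analogue of Guillemin's trace \cite{Gu}. The following lemma is the core of the paper. It is
proved in Sections \ref{S5}--\ref{S7}.

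\begin{lem}\label{key}
There is $T>0$ such that for $\chi\in C_c^\infty(T,\infty)$ the power series
$$
d_\chi(\zeta)=\exp\Bigl(-\sum_{n\ge1}\frac{\zeta^n}{n}\langle\mathfrak m_\lambda,\chi^{*n}\rangle\Bigr)
$$
is an entire function. It is locally bounded in $\zeta$, uniformly for $\lambda$ and $\chi$ in bounded
subsets of $\mathbb C$ and $C_c^\infty(T,\infty)$. As $\ve\to0$, the reciprocals of the nonzero
eigenvalues of $K_\ve$ converge to the zeros of $d_\chi$. This remains true if $K_\ve$ is formed with
a parameter $\lambda'\to\lambda$.
\end{lem}

\section{The limit spectrum and selection of the principal eigenfunction}

We deduce Theorems \ref{main} and \ref{select} from Lemma \ref{key} in five steps. Write
$\hat\chi(\mu)=\int\chi(\theta)e^{\mu\theta}{\rm d}\theta$.

\smallskip\noindent{\it Step I: Eigenvalues of $G_\ve$.}
The nonzero eigenvalues of $K_\ve$ are the nonzero values of $\hat\chi$ at the eigenvalues $\mu$ of
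$G_\ve$, with multiplicities. Indeed, the corresponding root spaces of $K_\ve$ are finite dimensional
and invariant under the semigroup. Taking $\chi=\chi_0e^{-i\theta\,{\rm Im}\,\mu}$ with a fixed
$\chi_0\ge0$ in \eqref{basic}, we get $\re\mu\le C$. Given a compact set, we can choose $\chi$ with
$\hat\chi\ne0$ on it. Lemma \ref{key} then bounds the number of eigenvalues of $G_\ve$ in this set.

Hence every sequence $\ve\to0$, $\lambda'\to\lambda$ has a subsequence along which the spectra of
$G_\ve(\lambda')$ converge to a discrete set with multiplicities $\{\mu_j\}$. Each $\hat\chi$ tends to
zero at infinity in $\{\re\mu\le C\}$. Therefore, for every $\chi\in C_c^\infty(T,\infty)$,
\begin{equation}\label{zeros}
\text{the zeros of }d_\chi\text{ are the numbers }1/\hat\chi(\mu_j)\text{ with }\hat\chi(\mu_j)\neq0 .
\end{equation}

\smallskip\noindent{\it Step II: Analytic continuation.}
Take $\chi\ge0$ with $\chi\ge1$ on $[2T,5T]$. Then $\chi^{*n}\ge C^{-n}$ on $[3nT,4nT]$, while
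$\langle\mathfrak m_0,\chi^{*n}\rangle\le C^n$ by Lemma \ref{key}. So $\mathfrak m_0$ grows at most
exponentially. Define $D(\lambda,\mu)$ by \eqref{D} with $c-\mu\rho$ in place of $c$. The periods
$t_\gamma$ and $\theta_\gamma$ are comparable by \eqref{clock}. Hence the series converges absolutely
in a convex domain that contains all $(\lambda,\mu)$ with $\re\mu\ge C(1+|\lambda|)$ and all
$(\lambda,0)$ with $\re\lambda\ge C$.

Now fix $\chi\in C_c^\infty(T,\infty)$ with $\chi\ge0$ and $\int\chi=1$. Let $H$ be smooth, $H=0$ on
$(-\infty,2T]$ and $H=1$ on $[3T,\infty)$. Then $\psi=H-H*\chi$ belongs to $C_c^\infty(T,\infty)$, and
$\sum_{n\ge0}\psi*\chi^{*n}=H$. Let $d(\zeta,\mu,\eta)$ be the function of Lemma \ref{key} formed with
$(\chi+\eta\psi)e^{-\mu\theta}$. It is entire in all variables, because it is locally bounded and its
Taylor coefficients in $\zeta$ are entire. For large $\re\mu$,
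\begin{equation}\label{laplace}
\langle\mathfrak m_\lambda,He^{-\mu\theta}\rangle=-\partial_\eta\log d(1,\mu,\eta)\big|_{\eta=0}.
\end{equation}
Thus the left side extends meromorphically in $\mu$. By \eqref{zeros}, near any point $(\mu_0,0)$ the
function $d(1,\mu,\eta)$ is a nonvanishing holomorphic function times finitely many factors
$1-(\hat\chi+\eta\hat\psi)(\mu_j-\mu)$. Such a factor contributes to \eqref{laplace} the term
$$
\frac{\hat\psi(\mu_j-\mu)}{1-\hat\chi(\mu_j-\mu)}=\frac{\widehat{H'}(\mu_j-\mu)}{\mu-\mu_j},
\qquad\text{where }\widehat{H'}(0)=1 .
$$
So the poles of \eqref{laplace} are simple, they are the points $\mu_j$, and their residues are the
multiplicities. In particular $\mu_j=\mu_j(\lambda)$ does not depend on the subsequence.

For a fixed point $x$ we have $e^{tc(x)}|\det(1-e^{tB_x})|^{-1}=\sum_\omega e^{t\omega}$, where
$\omega$ runs over \eqref{lattice}. Its contribution to \eqref{laplace} is therefore meromorphic, with
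a pole of residue one at each $(\omega-\lambda)/\rho(x)$. The contribution of the closed orbits differs
from $\partial_\mu\log D(\lambda,\mu)$ by an entire function. Let $\mathcal E_x$ be an entire function
whose zeros are the numbers \eqref{lattice}. Integrating \eqref{laplace}, we see that for every
$\lambda$
$$
\mathbf D(\lambda,\mu)=D(\lambda,\mu)\prod_{x\text{ fixed}}\mathcal E_x\bigl(\lambda+\mu\rho(x)\bigr)
$$
extends to an entire function of $\mu$ with zeros $\mu_j(\lambda)$. It is jointly holomorphic for large
$\re\mu$, hence entire in $\mathbb C^2$ by Hartogs' lemma.

It follows that $D(\lambda)=D(\lambda,0)$ is meromorphic, with poles among the numbers \eqref{lattice}.
Changing $c$ near the fixed points shifts these numbers by arbitrary real constants and leaves $D$
unchanged. Hence $D$ is entire.

\smallskip\noindent{\it Step III: Eigenvalues of $L_\ve$.}
Fix $\lambda_0$. Choose $r>0$ and a closed disc $\Delta$ centred at $\lambda_0$ such that
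$\mathbf D\ne0$ on $\Delta\times\{|\mu|=r\}$. By Steps I and II, for small $\ve$ and all
$\lambda\in\Delta$ the operator $G_\ve(\lambda)$ has no spectrum on $|\mu|=r$. Let $p_\ve(\lambda)$ be
the product of its eigenvalues in $|\mu|<r$. This function is holomorphic. It converges uniformly to
the product of the $\mu_j(\lambda)$ in that disc, which is $\mathbf D(\lambda,0)$ times a nonvanishing
holomorphic function.

The Riesz projection splits $G_\ve(\lambda)$ into an invertible operator and a matrix with determinant
$p_\ve(\lambda)$. By the operator logarithmic residue theorem \cite{GS}, the number of zeros of $p_\ve$
inside a contour in $\Delta$ equals
$$
\frac1{2\pi i}\tr\oint G_\ve^{-1}\partial_\lambda G_\ve\,{\rm d}\lambda
=\frac1{2\pi i}\tr\oint(\lambda-L_\ve)^{-1}{\rm d}\lambda .
$$
This is the number of eigenvalues of $L_\ve$ inside the contour. Hurwitz's theorem completes the proof
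of Theorem \ref{main}.

\smallskip\noindent{\it Step IV: The principal eigenvalue.}
The eigenvalue $\lambda_\ve$ is real, lies in $[\min c,\max c]$, and has the largest real part. By
Theorem \ref{main} it converges to the largest real part in the limit spectrum. The series for
$-\log D$ has nonnegative coefficients. To the right of its abscissa of convergence $D$ has no zeros.
If the abscissa is finite, it is a singular point of $\log D$ by Landau's theorem, hence a zero of $D$.
This proves the first assertion of Theorem \ref{select}.

\smallskip\noindent{\it Step V: Selection.}
By \cite[Section 3]{PRR} the functions $-\ve\log u_\ve$ are uniformly Lipschitz, and every limit $W$ is
a viscosity solution of $a\nabla W\cdot\nabla W-b\cdot\nabla W=0$, $\partial W/\partial\nu=0$. Such
solutions satisfy $W(x)-W(x')\le d_H(x,x')$, see \cite{I}. So $W$ is monotone along $\varphi^t$ and
constant on each $\mathcal A_k$. The function $W_*=W(\mathcal M)+d_H(\cdot,\mathcal M)$ satisfies the
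same inequality. Thus $f=W-W_*\le0$ vanishes on $\mathcal M$ and takes finitely many values on $\R$.

Suppose that $\min f<0$. Choose $\ell\in(\min f,0)$ and $\eta>0$ with $|f-\ell|>3\eta$ on $\R$. Put
$O=\{f\le\ell\}$. All orbits enter the open set $\{|f-\ell|>2\eta\}$ in bounded time. So there is $t_1$
such that every path on $[0,t_1]$ with action at most $\eta+\operatorname{osc}W$ meets this set.

Consider a path starting in $O$ whose action plus the increment of $W$ over $[0,t_1]$ is at most
$\eta$. On each subinterval this sum is nonnegative and dominates the increment of $f$. So $f$ never
increases by more than $\eta$. Consequently the path stays in $\{f\le\ell+\eta\}$, visits
$\{f<\ell-2\eta\}$, and ends in $\{f<\ell-\eta\}$.

Now write $u_\ve(x)=\E_x[e^{\int_0^{t_1}(c(X)-\lambda_\ve)}u_\ve(X_{t_1})]$ for $x\in O$. The process
$X$ satisfies a large deviation principle with the above action as its rate, uniformly in $x$
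\cite{AO}. Hence the paths that touch $\{f\ge\ell+2\eta\}$ or end in $\{f\ge\ell\}$ contribute only
$o(1)u_\ve(x)$. Let $c_1\ge0$ be smooth, supported in $\{f>\ell+2\eta\}$, and equal to $1$ on
$\mathcal M$. We have shown that
$$
e^{t_1(L_\ve-c_1-\lambda_\ve)}(\mathbf 1_Ou_\ve)\ge(1-o(1))\,\mathbf 1_Ou_\ve .
$$
So the principal eigenvalue of $L_\ve-c_1$ is at least $\lambda_\ve-o(1)$. By Step IV its limit is
strictly smaller than $\sigma(\mathcal M)=\lim\lambda_\ve$, a contradiction. Thus $W=W_*$, and
$\min W=0$ gives $W(\mathcal M)=0$. Theorem \ref{select} follows. \hfill$\square$

\begin{proof}[Proof of Proposition \ref{plane}]
By Peixoto's theorem \cite{Pe} and transversality, a generic $b$ extends to a Morse--Smale field on the
sphere and does not vanish on $\partial\Omega$, and $b_\nu$, $b_\tau$ have simple zeros. Generically,
also, no trajectory of $\dot x=b$ in $\overline\Omega$ leads from a saddle or a zero of $b_\nu$ to a
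saddle, a zero of $b_\nu$ or a zero of $b_\tau$. Indeed, as for saddle connections, such a connection
is broken by a perturbation in a flow box.

A reflected orbit that passes twice through the same zero of $b_\nu$ is periodic from then on. Hence
every limit set is one of finitely many fixed points and closed orbits. The closed orbits that meet
$\partial\Omega$ do not graze, and they are attracting since $N_x=\{0\}$ on their sliding arcs. So each
limit set is an attractor, a repeller, an interior saddle or an unstable boundary fixed point. No
nonconstant orbit joins points of the last two types, because its last interior arc would be an
excluded connection. Thus the limit sets form no cycle, and their union is $\R$.
\end{proof}

\section{Smooth representation of the reflected diffusion}\label{S5}

For $\theta\ge-1$ let $w(x,\theta)$ be given by \eqref{K} with $\chi(\theta+\cdot)$ in place of $\chi$.
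Then $w(\cdot,0)=K_\ve u$ and
\begin{equation}\label{ext}
(L_\ve-\lambda+\rho_\ve\partial_\theta)w=-\chi(\theta)\rho_\ve u,\qquad\partial w/\partial\nu=0 .
\end{equation}
All $\theta$-derivatives of $w$ are $O(\|u\|)$ by \eqref{basic}. Elliptic estimates on balls of radius
$\ve$ then give
\begin{equation}\label{crude}
|\partial_x^\alpha\partial_\theta^kw|\le C_{\alpha k}\,\ve^{-|\alpha|}\|u\|
\quad\text{away from }\supp u\times\supp\chi .
\end{equation}

In a small boundary patch take coordinates $(x',y)$ such that $\overline\Omega=\{y\ge0\}$ and $\nu$ is
parallel to $-\partial_y$. Dividing \eqref{ext} by $a\nabla y\cdot\nabla y$ we get
\begin{equation}\label{norm}
\ve\,\Sigma\Sigma^*\!:\!\nabla^2w+\tilde b\cdot\nabla w+\tilde cw+\tilde\rho\,\partial_\theta w=-f .
\end{equation}
Here $\Sigma$ is invertible with last row $(0,\dots,0,1)$, and
$\tilde b=b/(a\nabla y\cdot\nabla y)+O(\ve)$. Extend the coefficients so that they are constant outside
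a bounded set. Let $\mathbf B$ be an $N$-dimensional Brownian motion. Given a continuous function
$\beta$ on $[\tau_0,\tau_1]$ and an initial value, let $Y\ge0$ be the process reflected at zero,
$$
{\rm d}Y=\beta(\tau)\,{\rm d}\tau+\sqrt2\,h\,{\rm d}\mathbf B_N+{\rm d}\ell ,
$$
where $\ell$ increases only when $Y=0$. Let $Y^0$ be the solution for $h=0$.

Consider curves $\gamma_p(\tau)=(x'_p(\tau),r_p(\tau)Y^0(\tau))$ in a compact part of the patch. We
call this family \emph{admissible} if $x_p'$ and $\log r_p$ depend smoothly on the parameter $p$ as
Lipschitz functions of $\tau$, and
\begin{equation}\label{adm}
r_p^2\,\tilde b(\gamma_p)-\bigl(\dot x_p',\ \dot r_pY^0+r_p\beta\bigr)=O(h)
\quad\text{together with all $p$-derivatives.}
\end{equation}
The essential requirement is that $\beta$ and $Y^0$ do not depend on $p$. In an interior patch we omit
$y$ and $Y$ and take $r_p=1$. Below, $\|\cdot\|_q$ is the $L^q$ norm of the supremum over $\tau$.

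\begin{lem}\label{rep}
Let $\gamma_p$ be admissible and let $\tau_1-\tau_0$ be sufficiently small, independently of $\ve$.
There are processes $X^p,A^p,g^p$ such that the last coordinate of $X^p$ is $r_pY$,
\begin{equation}\label{mom}
\|\partial_p^\alpha(X^p-\gamma_p)\|_q\le Ch,\qquad\|\partial_p^\alpha A^p\|_q\le C,\qquad
\|\partial_p^\alpha g^p\|_{3/2}\le C
\end{equation}
for all $\alpha$ and $q<\infty$, and, for every stopping time $\mathfrak t\le\tau_1$ of $Y$,
\begin{equation}\label{FK}
w(\gamma_p(\tau_0),\theta)=\E\Bigl[g^p_{\mathfrak t}\,w(X^p_{\mathfrak t},\theta+A^p_{\mathfrak t})
+\int_{\tau_0}^{\mathfrak t}r_p^2\,g^p\,f(X^p,\theta+A^p)\,{\rm d}\tau\Bigr]+O(\ve^\infty)\|u\| .
\end{equation}
On the right one may insert fixed cutoffs equal to $1$ near the deterministic positions.
\end{lem}

\begin{proof}
Let $\Sigma'$ consist of the first $N-1$ rows of $\Sigma$. Put
\begin{equation}\label{Xi}
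X^p=(x_p'+\Xi,\ r_pY),\qquad{\rm d}\Xi=\sqrt2\,h\,r_p\Sigma'(X^p)\,{\rm d}\mathbf B,\qquad\Xi(\tau_0)=0 .
\end{equation}
Define $A^p=\int r_p^2\tilde\rho(X^p)\,{\rm d}\tau$ and
\begin{align*}
\Upsilon&=\bigl(\sqrt2\,h\,r_p\Sigma(X^p)\bigr)^{-1}
\bigl[r_p^2\tilde b(X^p)-(\dot x_p',\ \dot r_pY+r_p\beta)\bigr],\\
g^p&=\exp\Bigl(\int\Upsilon\cdot{\rm d}\mathbf B-\tfrac12\int|\Upsilon|^2{\rm d}\tau
+\int r_p^2\tilde c(X^p)\,{\rm d}\tau\Bigr).
\end{align*}
Since $Y$ does not depend on $p$, \eqref{Xi} is an equation without reflection whose coefficients are
smooth in $(p,\Xi)$. Differentiating it gives $\|\partial_p^\alpha\Xi\|_q\le Ch$. Moreover
$|Y-Y^0|\le Ch\sup|\mathbf B_N|$. This proves the first two bounds in \eqref{mom}. Together with
\eqref{adm} it gives $\|\partial_p^\alpha\Upsilon\|_q\le C$, and therefore
$\|\partial_p^\alpha\log g^p\|_q\le C$.

Next, $|\Upsilon|\le C(1+h^{-1}|X^p-\gamma_p|)$. The supremum of the right side has a Gaussian tail,
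uniformly in $\ve$. On a short interval we thus have $\E\exp(6\int|\Upsilon|^2)\le C$, whence
$\|g^p\|_2\le C$ by the Cauchy--Schwarz and Doob inequalities. H\"older's inequality gives the last
bound in \eqref{mom}.

By It\^o's formula and \eqref{norm}, the expression in brackets in \eqref{FK} is a martingale as long
as $X^p$ stays in the patch. The term with ${\rm d}\ell$ vanishes by the boundary condition. Deviations
of order one from the deterministic positions have negligible probability. As $\|g^p\|_2\le C$, they
contribute negligibly.
\end{proof}

We shall use three kinds of admissible families of reflected orbits.

\smallskip\noindent{\it (i) Interior arcs.} The parameter $p$ is the initial point.

\smallskip\noindent{\it (ii) Landing and sliding.} Near $\Gamma$ take $y$ from \eqref{eik}. The last
component of $\tilde b$ is then $-1+O(\ve)$. The orbits starting at $(p,y_0)$, with $y_0\ge0$ fixed,
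are admissible with $\beta=-1$ and $r_p=1$, uniformly in $y_0$.

\smallskip\noindent{\it (iii) Exit from the boundary.} Near an exit point let $y$ be the distance to
$\partial\Omega$, and let $p$ parametrize $\{b_\nu=0\}$. Consider the reflected orbit of
$b/(a\nabla y\cdot\nabla y)$ that slides for $t<0$ and leaves the boundary at $p$ when $t=0$. For
$t\le0$ write the $y$-component of this field along the orbit as $t\,m_p^-(t)$. For $t\ge0$ write the
height of the orbit as $y=t^2m_p^+(t)/2$. By ({\bf b1}) the functions $m_p^\pm$ are smooth and
positive, and $m_p^+(0)=m_p^-(0)$. Extend $m_p^+$ to a positive function that is constant for large
$t$. Define a new time $\tau$ by
$$
\tau^3=3\int_0^ts^2m_p^-(s)^2\,{\rm d}s\quad(t\le0),\qquad
\tau^{-3}=3\int_t^\infty s^{-4}m_p^+(s)^{-2}\,{\rm d}s\quad(t>0).
$$
Substituting $s=ts'$ shows that $\tau/t$ and its $p$-derivatives are $C^1$ on each side of $t=0$. Both
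one-sided limits of $\tau/t$ equal $m_p^\pm(0)^{2/3}$. We have ${\rm d}t/{\rm d}\tau=r_p^2$, where
$$
r_p=\frac{\tau}{t\,m_p^-}\quad(t<0),\qquad r_p=\frac{t^2m_p^+}{\tau^2}\quad(t>0).
$$
Both expressions tend to $m_p^\pm(0)^{-1/3}$ at $t=0$, so $r_p$ has the required regularity. Take
$\beta(\tau)=\tau$ and $Y^0=\max(\tau,0)^2/2$ on $[\tau_0,\tau_1]$, where $\tau_0<0<\tau_1$. For
$\tau<0$ the last component of \eqref{adm} is the identity $r_p^2\,t\,m_p^-=r_p\tau$. For $\tau>0$ it
follows by differentiating $y=r_pY^0$. The other components hold by the equation of the orbit. So this
family is admissible.

\section{Smoothing and propagation of oscillations}\label{S6}

We use two elementary facts. First, a negligible function with polynomially bounded derivatives has
negligible derivatives, by interpolation. This applies to the remainder in \eqref{FK} whenever
\eqref{crude} holds at the initial point. Second, on a box, bounds for all pure derivatives give bounds
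for all mixed derivatives. To see this, extend the function by higher order reflections and use the
Fourier transform. We also apply this fact after rescaling the sides of the box.

\begin{lem}\label{smooth}
Let $x_0\in\Omega'$, and let the right side of \eqref{ext} vanish in a fixed neighbourhood of
$(x_0,\theta_0)$. In a smaller neighbourhood, in the chart centred at $x_0$,
$$
|\partial_v^{\alpha}(h\partial_z)^{\alpha'}\partial_\theta^kw|\le C_{\alpha\alpha'k}\|u\| .
$$
\end{lem}

\begin{proof}
Let $\|u\|=1$. Call a derivative tangential if it acts along the level sets of $y$. In an interior
chart all $x$-derivatives count as tangential.

We first use a coupling by change of measure, in the spirit of \cite{ATW}. Take one orbit $\gamma$ of
type (i) or (ii) on $[0,\tau_1]$, and add $hp(1-\tau/\tau_1)$, $|p|\le1$, to its $x'$-component. This
family is admissible, and its end point does not depend on $p$. Equation \eqref{Xi} contains $p$ only
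through $hp$. Hence $\partial_p^\alpha X^p_{\tau_1}=O(h^2)=O(\ve)$ in every $L^q$ for $\alpha\ne0$.
Differentiating \eqref{FK} and using \eqref{crude}, we find that tangential derivatives of $w$ of order
$j$ are $O(h^{-j})$. The same holds for $\partial_\theta^kw$.

Let $\mathcal D$ be the algebra generated by $\partial_\theta$, by $h$ times the tangential
derivatives, and by uniformly smooth coefficients. It is preserved by commutation with coordinate
derivatives. Write $f=\mathcal O(h^m)$ if $\Lambda f=O(h^m)$ locally uniformly for all
$\Lambda\in\mathcal D$. We have shown that $w=\mathcal O(1)$. This settles the case of an interior
fixed point. At other interior points \eqref{ext} reads $\partial_sw=\Lambda w$ with
$\Lambda\in\mathcal D$. Hence $\partial_s^jw\in\mathcal Dw$, as required.

In a boundary chart \eqref{ext} reads
\begin{equation}\label{collar}
\partial_yw=\Lambda_0w+h\Lambda_1\partial_yw+\ve\partial_y^2w,\qquad\Lambda_0,\Lambda_1\in\mathcal D .
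\end{equation}
Interpolation in $y$ between $w=\mathcal O(1)$ and \eqref{crude} gives
$\partial_y^jw=\mathcal O(h^{-2j-1})$. Suppose that the $y$-derivatives of order less than $j$ are
$\mathcal O(1)$. Then $f=\partial_y^jw$ satisfies $f-\ve\partial_yf=f_1$ with
$f_1=h\Lambda_1f+\mathcal O(1)$. For $y<y_1$,
$$
f(y)=e^{-(y_1-y)/\ve}f(y_1)+\frac1\ve\int_y^{y_1}e^{-(y'-y)/\ve}f_1(y')\,{\rm d}y' .
$$
So $f=\mathcal O(h^{-m})$, $m\ge1$, implies $f=\mathcal O(h^{1-m})$. By induction
$\partial_y^jw=\mathcal O(1)$ for all $j$. This settles the case of a boundary fixed point.

It remains to bound $\partial_s^jw$. Substituting \eqref{collar} repeatedly into its own right side
gives, for every $m$, an operator $\Lambda\in\mathcal D$ with
$\partial_yw=\Lambda w+\mathcal O(h^m)$. The Neumann condition says that
$(b_\tau-b)\cdot\nabla w=0$, that is, $\partial_sw=-\partial_yw$ at $y=0$. Taking $m\ge j$ and
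iterating, we obtain $\partial_s^jw=\mathcal O(1)$ on $\{y=0\}$.

For small $y>0$ use a family of type (ii), stopped at the first zero of $Y$. This zero precedes
$\tau_1$ except on a negligible event, so \eqref{FK} involves only boundary values of $w$. Since $z$ is
constant along $\gamma_p$, the derivatives of $z(X^p_{\mathfrak t})$ with respect to the initial value
of $s$ are $O(h)$. Differentiating \eqref{FK} now gives $\partial_s^jw=O(1)$.
\end{proof}

Let $x_0$ and $x_1=\varphi^{t_1}x_0$ be points of $\R\cap\Omega'$, each lying in a chart. Let the clock
reading at time $t_1$ be $\theta_1\ge T$, where $T$ exceeds the clock time needed to reach the boundary
within a boundary chart. If $x_0$ is not fixed, the Poincar\'e map between the charts is a smooth map
$z\mapsto F(z)$. If $x_0$ is fixed, let $F(z)=F_{v,\theta}(z)$ be the $z$-coordinate of the orbit of
$(v,z)$ at clock time $\theta$.

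Fix a small $\kappa>0$. A family of functions $\phi$ is an \emph{amplitude} if
$|\partial^\alpha\phi|\le C_\alpha\ve^{-\kappa|\alpha|}$ for all $\alpha$.

\begin{lem}\label{wave}
There are neighbourhoods $U_0\ni x_0$, $U_1\ni x_1$ and $\mathcal I\ni\theta_1$, independent of
$\kappa$, with the following property. Let $\supp\chi\subset\mathcal I$, let $\phi$ be an amplitude
supported in $U_1$, and let $h|\xi|\le2\ve^{-\kappa}$. If $x_0$ is not fixed, then
$$
K_\ve(\phi\,e^{i\xi\cdot z})=\psi\,e^{i\xi\cdot F(z)}+O(\ve^\infty)\ \text{ in }U_0,\qquad
|\partial_z^\alpha\psi|\le C_\alpha\ve^{-\kappa|\alpha|}.
$$
If $x_0$ is fixed, the left side is an integral over $\theta\in\mathcal I$ of such expressions. For
$K_0$ the same holds with no remainder and with
$|\partial_z^\alpha\psi|\le C_\alpha\|\phi\|_{C^{|\alpha|}}$.
\end{lem}

\begin{proof}
The assertion on $K_0$ holds because the landing and exit times depend smoothly on the initial point.
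Let $\ve>0$ and $u=\phi e^{i\xi\cdot z}$, and suppose first that $x_0$ is not fixed.

Transport the coordinate $z$ of the chart at $x_1$ along the flow. This gives a smooth first integral
$Z$ near each point of the orbit that lies in $\Omega'$, and $Z=F(z)$ near $x_0$. Say that $w$ is a
\emph{wave} at time $t$ if $e^{-i\xi\cdot Z}w$ is an amplitude near the point $(\varphi^tx_0,A_t)$. The
curve formed by these points has no self-intersections, by \eqref{clock}.

Divide the orbit into finitely many short arcs of types (i)--(iii), with end points in $\Omega'$. Let
the last arc be of type (i) or (ii) and contain the time $t_1$ in its interior. If
$U_1\times\mathcal I$ is small, the source in \eqref{ext} vanishes near all other arcs. By localization,
$w$ is negligible near the end of the last arc. We show, going backwards, that $w$ is a wave at the
beginning of every arc.

Include the arc in its admissible family. In \eqref{FK} both $f$ and the terminal value of $w$ are
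amplitudes times $e^{i\xi\cdot Z}$, up to negligible terms. We have
$Z(\gamma_p(\tau))=Z(\gamma_p(\tau_0))$. By \eqref{mom}, all $p$-derivatives of
$\xi\cdot(Z(X^p)-Z(\gamma_p))$ are $O(\ve^{-\kappa})$ in every $L^q$. Hence
\begin{equation}\label{pder}
\bigl|\partial_p^\alpha\bigl[(e^{-i\xi\cdot Z}w)(\gamma_p(\tau_0),\theta)\bigr]\bigr|
\le C_\alpha\ve^{-\kappa|\alpha|}.
\end{equation}
The pure $\theta$-derivatives are bounded. For type (i) this finishes the step. For type (ii),
\eqref{pder} controls the tangential derivatives. The derivatives along $b$ are bounded by Lemma
\ref{smooth}, since $Z$ is constant along $b$.

For type (iii), $(p,\tau_0)$ are coordinates on $\Gamma$ near the initial point, and
$\partial_{\tau_0}$ is a multiple of $\partial_s$. By \eqref{pder} and Lemma \ref{smooth}, the boundary
trace of $e^{-i\xi\cdot Z}w$ is an amplitude. One more step of type (ii), stopped at the first zero of
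$Y$, extends this to a neighbourhood in $\overline\Omega$. This completes the induction.

Now let $x_0$ be fixed. By the choice of $\rho$ we have $\tilde\rho=1$ near $x_0$, so the time $\tau$
of families (i) and (ii) is the clock. The proof of \eqref{FK} therefore also expresses
$e^{(\theta+\tau)G_\ve}u$ through $e^{\theta G_\ve}u$. Use the phase $Z_\theta(v,z)=F_{v,\theta}(z)$.
At a boundary point $F_{y,\theta}$ is the flow of $b_\tau/\rho_0$ at time $\max(\theta-y,0)$, so all
its $z$-derivatives are Lipschitz. Since $r_p=1$, differentiation in $p$ produces only $z$-derivatives
of the phase and the amplitude. Thus the argument for \eqref{pder} applies, with the remainders carried
along in the supremum norm. After finitely many steps we get the assertion for $e^{\theta G_\ve}u$. It
remains to integrate against $\chi$.
\end{proof}

\section{Convergence of determinants: proof of Lemma \ref{key}}\label{S7}

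Cover $\R\cap\supp\rho$ by compact parts of finitely many charts, so small that Lemma \ref{smooth}
applies in them to $K_\ve u$ whenever $T\ge1$. For $x\in\R$ in an interior chart, identify the
$z$-space with $N_x$. In a boundary chart identify it with $N_{\hat x}$, where $\hat x\in\R$ is the
point at which the orbit of $x$ reaches $\Gamma$. Then the derivatives $F'$ at points of $\R$ are the
maps $P^t$.

\begin{lem}\label{form}
There are $T\ge1+\max\rho$ and $\kappa_0>0$, and in each chart a continuous family of quadratic forms
$Q_x$, $x\in\R$, such that in the setting of Lemma \ref{wave}
$$
Q_{x_0}(F'^*\xi)\le Q_{x_1}(\xi)-3\kappa_0|\xi|^2 .
$$
\end{lem}

\begin{proof}
The spaces $E_x$ are continuous on $\R\cap\Omega$ and on $\R\cap\Gamma$. Indeed, the derivative $P$ of
a long Poincar\'e map is continuous in $x$, contracts $E_x$, and satisfies
$|Pe|\ge C^{-1}e^{t/C}\operatorname{dist}(e,E_x)$. Next write $P^t$ as a product of maps over bounded
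times. These are bounded because $\varphi^t$ is Lipschitz. Summing a geometric series gives
$\|S'U^{-1}\|\le C$.

Write $\xi=(\xi',\xi'')$ according to $E\oplus E^\perp$. Then
$P^*\xi=\bigl(S^*\xi',\,U^*(\xi''+(S'U^{-1})^*\xi')\bigr)$. Put $Q(\xi)=|\xi'|^2-\delta^2|\xi|^2$ with
$\delta$ small, and take $t$ large. If $|\xi'|\ge2\delta|\xi|$, then $Q(\xi)\ge3\delta^2|\xi|^2$ and
$Q(P^*\xi)\le\delta^2|\xi|^2$. Otherwise $|P^*\xi|\ge2|\xi|$, so $Q(P^*\xi)\le-3\delta^2|\xi|^2$. In
both cases $Q$ decreases by at least $2\delta^2|\xi|^2$.
\end{proof}

Let $\supp\chi\subset[T,T']$, and fix a disc $|\zeta|<R_0$. All estimates below are uniform for
$\lambda$ and $\chi$ in bounded sets. We shall show that $d_\chi$ is holomorphic and bounded in this
disc, and that $K_\ve$ has the following property.
\begin{itemize}
\item[({\bf S})] In the disc, the reciprocals of the eigenvalues converge to the zeros of $d_\chi$, and
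$(1-\zeta K_\ve)^{-1}$ is polynomially bounded on compact sets free of these zeros.
\end{itemize}
Property ({\bf S}) is stable under negligible perturbations, as one sees by comparing Riesz
projections. It passes from $BA$ to $AB$ when $A$ and $B$ are polynomially bounded, since
$(1-\zeta AB)^{-1}=1+\zeta A(1-\zeta BA)^{-1}B$. It also passes from the diagonal part of a bounded
block triangular operator, with a fixed number of blocks, to the operator itself.

\smallskip\noindent{\it Step I: Localization near $\R$.}
Take smooth functions $\pi_i$ with $\sum\pi_i=1$ on $\supp\rho$, and cutoffs $\tilde\pi_i$ equal to $1$
on $\supp\pi_i$. Let the \emph{cells} $\supp\tilde\pi_i$ meet $\supp\rho$ and have diameter at most
$\delta$. As $K_\ve-K_\ve\sum\tilde\pi_j\pi_j$ is negligible, it suffices to prove ({\bf S}) for the
block operator $(\pi_iK_\ve\tilde\pi_j)$.

Draw an edge $i\to j$ if an orbit from cell $i$ reaches cell $j$ at a clock time in $[T,T']$. Blocks
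with no edge are negligible by localization. The remaining operator is triangular with respect to the
strongly connected components of the graph. So we may keep only the edges that lie on cycles.

A cycle is a closed $2\delta$-chain. Its cells therefore approach $\R\cap\supp\rho$ as $\delta\to0$.
Assign to each of them a nearest point $x_i$ of this set, a chart, and the form $Q_i=Q_{x_i}$. The
triples $(x_0,x_1,\theta_1)$ of Lemma \ref{wave} with $x_0,x_1\in\supp\rho$ and $\theta_1\le T'$ form a
compact set. Hence we can fix $\delta$ and split $\chi$ by a fine partition of unity, so that every
piece of every retained block is either negligible by localization or covered by Lemma \ref{wave}. In
the second case we can also arrange that
\begin{equation}\label{Q}
Q_i(F'(z)^*\xi)\le Q_j(\xi)-2\kappa_0|\xi|^2\quad\text{on cell }i .
\end{equation}

\smallskip\noindent{\it Step II: Reduction to a matrix.}
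In each chart regard $z$ as a point of a torus and $v$ as a point of a cube. Let $\mathsf T_n(v)$ be
the products of Chebyshev polynomials on this cube. They satisfy $\|\mathsf T_n\|=1$ and
$\|\mathsf T_n\|_{C^q}\le C_q\langle n\rangle^{2q}$, where $\langle n\rangle=1+|n|$. The Chebyshev
coefficients of a smooth function decay rapidly.

Take a smooth function $\psi_0(\xi)$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Split each
$\psi_0(2^{-j}\xi)-\psi_0(2^{1-j}\xi)$, $j\ge1$, in the same way up to dilation, into finitely many
smooth functions. This gives a partition of unity $\psi_k$. For $k\neq0$ we require that
$\supp\psi_k\subset\{|\xi-\xi_k|\le\delta_1|\xi_k|\}$, where $|\xi_k|\ge1$ and $\delta_1$ is small. Put
$\xi_0=0$. If there is no variable $z$, only $k=0$ occurs.

For $I=(i,n,k)$ let $\Psi_I$ take the $n$-th Chebyshev term and apply the Fourier multiplier $\psi_k$.
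These operators are uniformly bounded in the supremum norm. The range of $\Psi_I$ lies in the span
$\mathcal H_I$ of the functions $\mathsf T_n(v)e^{i\xi\cdot z}$ with integer $\xi\in\supp\psi_k$. For
$J=(j,n',l)$ put
$$
M^\ve_{IJ}=\Psi_I\pi_iK_\ve\tilde\pi_j:\ \mathcal H_J\to\mathcal H_I
$$
if the edge $i\to j$ is retained, and $M_{IJ}^\ve=0$ otherwise. Let $M^\ve$ be the finite block matrix
formed by the indices with $|n|^2\le\ve^{-\kappa}$ and $h|\xi_k|\le\ve^{-\kappa}$. By Lemma
\ref{smooth} the other indices contribute negligibly to $\pi_iK_\ve$. So it suffices to prove ({\bf S})
for $M^\ve$. Lemma \ref{smooth} and \eqref{basic} also give, for $\ve\ge0$,
\begin{equation}\label{cn}
\|M^\ve_{IJ}\|\le c_n,\qquad\text{where } c_n=O(\langle n\rangle^{-q})\text{ for every }q .
\end{equation}

\smallskip\noindent{\it Step III: The triangular part and the nuclear part.}
Fix $C_0\ge4+4\sup\|F'\|$. Call the block $(I,J)$ \emph{descending} if
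$$
l\ne0,\qquad|\xi_k|\le C_0|\xi_l|,\qquad Q_i(\xi_k)\le Q_j(\xi_l)-\kappa_0|\xi_l|^2 .
$$
Write $M^\ve=M_1^\ve+M_2^\ve$, where $M_1^\ve$ consists of the descending blocks. Then $M_1^\ve$ is
nilpotent. For a descending block,
\begin{equation}\label{gain}
\arsinh Q_j(\xi_l)-\arsinh Q_i(\xi_k)\ge C^{-1}\log\bigl(2+|\xi_l|/\langle\xi_k\rangle\bigr).
\end{equation}
Indeed, both arguments are $O(|\xi_l|^2)$, so the mean value theorem bounds the left side below by a
positive constant. If $|\xi_l|/\langle\xi_k\rangle$ is large, then
$Q_j(\xi_l)\ge\kappa_0|\xi_l|^2/2$, which gives the logarithm.

Equip $\bigoplus\mathcal H_I$ with the norm $\sum\omega_I\|u_I\|$, where
$$
\omega_I=(1+|n|/n_0)^{q+3}\exp\bigl(m\arsinh Q_i(\xi_k)\bigr),\qquad q=8m+4N+2 .
$$
Given $m$, choose $n_0$ so that $\sum c_n(1+|n|/n_0)^{q+3}\le2\sum c_n$. By \eqref{cn} and
\eqref{gain}, the weighted column sums of $M_1^\ve$ tend to zero as $m\to\infty$, uniformly in $\ve$
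and $\kappa$. Fix $m$ so that $\|M_1^\ve\|\le1/(2R_0)$.

Consider now a block that is not descending, and put
$R=\max(\langle\xi_k\rangle,\langle\xi_l\rangle)$. By \eqref{Q}, if $\delta_1$ is small and $R$ is
large, then
$$
|F'(z)^*\xi-\eta|\ge R/C\qquad(\xi\in\supp\psi_l,\ \eta\in\supp\psi_k).
$$
Apply Lemma \ref{wave} with $\phi=\tilde\pi_j\mathsf T_{n'}$, and integrate by parts in $z$ in each of
the $O(R^{2N})$ Fourier coefficients. For $\ve=0$ this gives
$\|M^0_{IJ}\|\le C\langle n'\rangle^{2q}R^{2N-q}$. The geometric mean with \eqref{cn} is
$$
\|M^0_{IJ}\|\le Cc_n^{1/2}\langle n'\rangle^{q}R^{N-q/2}.
$$
We have $\dim\mathcal H_I\le CR^N$, and the ratio of the frequency weights is at most $CR^{4m}$. Since
$n'$ has at most two components, it follows that
\begin{equation}\label{nuc}
\sum_{(I,J)\text{ not descending}}\dim\mathcal H_I\,\frac{\omega_I}{\omega_J}\,\|M^0_{IJ}\|<\infty .
\end{equation}

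Let $\ve>0$. If $R\ge\ve^{-2\kappa}$, each integration by parts gains $\ve^\kappa$, so $M^\ve_{IJ}$ is
negligible. If $R<\ve^{-2\kappa}$, then $\|M^\ve_{IJ}-M^0_{IJ}\|\le Ch\ve^{-2\kappa}$ by \eqref{basic}.
In this second range the number of blocks, their dimensions and the ratios of weights are all
$O(\ve^{-C\kappa})$, with $C$ depending only on $m$ and $N$. Fix $\kappa$ sufficiently small. Then
$M_2^\ve$ differs by $o(1)$, in nuclear norm, from the corresponding truncation of $M_2^0$. By
\eqref{nuc} its nuclear norm is bounded.

In any finite dimensional normed space, Hadamard's inequality gives
$|\det(1+A)|\le\sum_jj^{j/2}\|A\|_{\rm nuc}^j/j!$. Since $M_1^\ve$ is nilpotent,
$$
\det(1-\zeta M^\ve)=\det(1+A),\qquad A=-\zeta(1-\zeta M_1^\ve)^{-1}M_2^\ve .
$$
So these determinants are uniformly bounded in the disc. Apply the same inequality to the left side of
the identity
$$
\det(1+A+e\otimes e^*)=\det(1+A)\bigl(1+e^*((1+A)^{-1}e)\bigr),\qquad\|e\|=\|e^*\|=1 .
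$$
It shows that $(1-\zeta M^\ve)^{-1}$ is bounded wherever the determinant stays away from zero. The
weights and their reciprocals are polynomially bounded. By the theorems of Montel and Hurwitz, all our
claims now follow from
\begin{equation}\label{traces}
\tr\,(M^\ve)^r\to\langle\mathfrak m_\lambda,\chi^{*r}\rangle,\qquad r=1,2,\dots
\end{equation}

\smallskip\noindent{\it Step IV: The traces.}
Expand the trace over cyclic sequences of indices. Each sequence contains a block that is not
descending. Hence \eqref{nuc} and the column bound for descending blocks give a summable majorant, up
to a total error $o(1)$. Each block converges by \eqref{basic}. So the trace converges to the
corresponding absolutely convergent series for $K_0$. We sum this series first over all Chebyshev
indices, and then over the frequencies with the cutoff $\psi_0(2^{-j}\xi)$, letting $j\to\infty$.

The orbits of all points of a cell with the same $z$ merge. Parametrize their common orbit by the clock
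$\vartheta$. Then each piece of $\pi_iK_0\tilde\pi_{i'}$ has the form
$$
u\mapsto\int\mathsf k(v,z,\vartheta)\,u\bigl(V(z,\vartheta),F(z,\vartheta)\bigr)\,{\rm d}\vartheta .
$$
Here $\mathsf k$, its $v$-derivatives and $V$ are continuous, and $F$ depends on $\vartheta$ only at
fixed points. The Chebyshev series of $\mathsf k$ in $v$ converges uniformly. Let $\mathfrak d_j$ be
the convolution kernel of the cutoff; these kernels form an approximate identity. A cyclic sequence of
$r$ pieces contributes
$$
\int\prod_{l\in\mathbb Z/r\mathbb Z}\mathfrak d_j(F_{l-1}-z_l)\,
\mathsf k_l(V_{l-1},z_l,\vartheta_l)\,{\rm d}z_l\,{\rm d}\vartheta_l,
$$
where $V_l$ and $F_l$ are evaluated at $(z_l,\vartheta_l)$.

By \eqref{Q} the solutions of the system $z_l=F_{l-1}$ are nondegenerate. As $j\to\infty$, the integral
concentrates on them with the factor $|\det(1-F_r'\cdots F_1')|^{-1}$. The points
$x_l=(V_{l-1},F_{l-1})$ then lie on one closed orbit $\gamma$ or coincide with a fixed point. The factor
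$\mathsf k_l$ becomes $\pi_{i_l}(x_l)\chi(\theta_l)e^{\int(c-\lambda)}$, where the clock time
$\theta_l$ and the integral are taken from $x_l$ to $x_{l+1}$. Summation over cells and pieces removes
the partitions of unity.

For the $k$-th iterate of $\gamma$ it remains to integrate over $x_1\in\gamma$ and over
$\theta_1+\dots+\theta_r=k\theta_\gamma$. This yields $\theta_\gamma\chi^{*r}(k\theta_\gamma)$, and so
the first sum in \eqref{m}. At a fixed point the $\theta_l$ are unconstrained, and we obtain the second
sum. This proves \eqref{traces}. As $R_0$ was arbitrary, Lemma \ref{key} follows. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{AO} Anderson, R.F.; Orey, S. Small random perturbation of dynamical systems with reflecting
boundary. {\sl Nagoya Math. J.} {\bf 60} (1976), 189--216.

\bibitem{ATW} Arnaudon, M.; Thalmaier, A.; Wang, F.-Y. Harnack inequality and heat kernel estimates on
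manifolds with curvature unbounded below. {\sl Bull. Sci. Math.} {\bf 130} (2006), 223--233.

\bibitem{BT} Baladi, V.; Tsujii, M. Dynamical determinants and spectrum for hyperbolic diffeomorphisms.
{\sl Contemp. Math.} {\bf 469} (2008), 29--68.

\bibitem{BKL} Blank, M.; Keller, G.; Liverani, C. Ruelle--Perron--Frobenius spectrum for Anosov maps.
{\sl Nonlinearity} {\bf 15} (2002), 1905--1973.

\bibitem{DR} Dang, N.V.; Rivi\`ere, G. Pollicott--Ruelle spectrum and Witten Laplacians.
{\sl J. Eur. Math. Soc.} {\bf 23} (2021), 1797--1857.

\bibitem{DG} Dyatlov, S.; Guillarmou, C. Pollicott--Ruelle resonances for open systems.
{\sl Ann. Henri Poincar\'e} {\bf 17} (2016), 3089--3146.

\bibitem{DZ} Dyatlov, S.; Zworski, M. Stochastic stability of Pollicott--Ruelle resonances.
{\sl Nonlinearity} {\bf 28} (2015); arXiv:1407.8531.

\bibitem{FRS} Faure, F.; Roy, N.; Sj\"ostrand, J. Semi-classical approach for Anosov diffeomorphisms
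and Ruelle resonances. {\sl Open Math. J.} {\bf 1} (2008), 35--81.

\bibitem{GS} Gohberg, I.C.; Sigal, E.I. An operator generalization of the logarithmic residue theorem
and the theorem of Rouch\'e. {\sl Math. USSR Sb.} {\bf 13} (1971), 603--625.

\bibitem{Gu} Guillemin, V. Lectures on spectral theory of elliptic operators.
{\sl Duke Math. J.} {\bf 44} (1977), 485--517.

\bibitem{I} Ishii, H. Weak KAM aspects of convex Hamilton--Jacobi equations with Neumann type boundary
conditions. {\sl J. Math. Pures Appl.} {\bf 95} (2011), 99--135.

\bibitem{K80} Kifer, Yu. On the principal eigenvalue in a singular perturbation problem with hyperbolic
limit points and circles. {\sl J. Differential Equations} {\bf 37} (1980), 108--139.

\bibitem{K90} Kifer, Yu. Principal eigenvalues, topological pressure, and stochastic stability of
equilibrium states. {\sl Israel J. Math.} {\bf 70} (1990), 1--47.

\bibitem{Le} Lewowicz, J. Lyapunov functions and topological stability.
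{\sl J. Differential Equations} {\bf 38} (1980), 192--209.

\bibitem{LS} Lions, P.-L.; Sznitman, A.-S. Stochastic differential equations with reflecting boundary
conditions. {\sl Comm. Pure Appl. Math.} {\bf 37} (1984), 511--537.

\bibitem{LLZ} Liu, S.; Lou, Y.; Zhou, M. Principal eigenvalue for some elliptic operators with large
drift: Neumann boundary conditions. arXiv:2405.09031.

\bibitem{Pe} Peixoto, M.M. Structural stability on two-dimensional manifolds.
{\sl Topology} {\bf 1} (1962), 101--120.

\bibitem{PRR} Piatnitski, A.; Rybalko, A.; Rybalko, V. Singularly perturbed spectral problems with
Neumann boundary conditions. {\sl Complex Var. Elliptic Equ.} {\bf 61} (2016), 252--274.

\end{thebibliography}
\end{document}
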